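\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\baselineskip=15pt

\title[Affine structures on connected sums]{Affine structures on connected sums of three--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $N$ be a closed orientable three--manifold. We prove that $N\# N'$ admits a flat affine structure for some closed orientable three--manifold $N'$. In particular, closed affine three--manifolds need not be prime.
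\end{abstract}

\maketitle

\section{Introduction}

An affine structure on a manifold is an atlas whose coordinate changes are locally affine maps. This amounts to a connection on the tangent bundle with neither curvature nor torsion. The structure is \emph{special} if it has a parallel volume form. The simplest closed examples are the flat tori and the \emph{Hopf manifolds} $(\RR^n\setminus\{0\})/\langle g\rangle$, where $g$ is a linear expansion.

Loftin proved a Donaldson--Uhlenbeck--Yau theorem for compact special affine manifolds \cite{Lo09}. It was extended to principal bundles in \cite{BL} and to Higgs bundles in \cite{BLS}. As explained in \cite{BL}, one purpose of this theory is to approach the classification of affine manifolds of low dimension. In dimension three, a classification begins with the prime decomposition, and Goldman asked whether every closed affine three--manifold is prime (see \cite{Ch14b}).

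The known results point to a positive answer. Smillie showed that connected sums of manifolds with finite fundamental groups are not affine \cite{Sm}. Cooper and Goldman showed that $\RR P^3\#\RR P^3$ is not even projective \cite{CG}. Choi proved that closed special affine three--manifolds, and more generally $2$--convex ones, are irreducible \cite{Ch00}, and Wu obtained a partial result on embedded spheres \cite{Wu}. A positive answer in general was announced in the preprint \cite{Ch14a}. Choi's later paper \cite{Ch14b} leaves the question open, and identifies the remaining difficulty as the possible presence of certain solid tori, such as halves of Hopf manifolds.

We show that the answer is negative, and that there is no restriction at all on the orientable summands (see Theorem \ref{completion} and Theorem \ref{existence}):

\begin{theorem}\label{thm0}
For every closed connected orientable three--manifold $N$, there is a closed connected orientable three--manifold $N'$ such that $N\# N'$ admits an affine structure.
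\end{theorem}

Theorem \ref{thm0} contradicts the statement announced in \cite[Theorem 1.2]{Ch14a}. It is consistent with \cite{Ch14b}, because our examples do contain halves of Hopf manifolds. It has the same form as the theorems of Taubes on anti--self--dual metrics \cite{Ta} and of Kapovich on conformally flat four--manifolds \cite{Ka}.

As in \cite{Ka}, we first build a singular structure and then remove the singularities. The singular structures come from the slit construction, familiar for translation surfaces. A closed singular geodesic with holonomy of saddle type can be replaced by a flat torus. This resembles Fried's blow--up of a periodic orbit \cite{Fr}, and the local model is a quotient of Hopf type (compare \cite{ST}). The main difficulty is that making one singular curve into a saddle creates new singular curves. We overcome it by a counting argument, which repairs about $n^3$ curves at the price of about $n^2$ new ones. The essential spheres are then obtained by attaching Hopf manifolds at the four vertices of a tetrahedron.

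\section{Preparations and statement of the theorems}

Manifolds are three--dimensional and oriented, but not necessarily connected. Charts and gluing maps preserve orientation, apart from the reflection in Lemma \ref{resolution}. We pass freely between the topological, piecewise linear and smooth categories.

\begin{definition}
A \emph{branched affine manifold} is a manifold $Y$ with a compact link $\LL$ and an affine structure on $Y\setminus\LL$, subject to the following condition. Every point of $\LL$ has a neighborhood which is, by a map affine off $\LL$, the double cover of a ball in $\RR^3$ branched along a union of two radii.

A component of $\LL$ without corners has a holonomy, which is an affine map preserving a line. The component is a \emph{saddle} if, for one of its orientations, the linear holonomy has an eigenvalue $\mu>1$ along this line and two eigenvalues of modulus less than $1$.
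\end{definition}

\begin{lemma}\label{resolution}
If $Y$ is closed and all components of $\LL$ are saddles, then $Y\setminus \LL$ embeds affinely in a closed orientable affine manifold.
\end{lemma}

\begin{proof}
Fix a component of $\LL$. In suitable affine coordinates $(w,h)\in\RR^2\times\RR$, its holonomy is $A(w,h)=(Cw,\mu h)$, where $C$ is a contraction, and it develops onto the ray $\{w=0,\ h>0\}$. Since $C$ acts freely, properly and cocompactly on $\RR^2\setminus\{0\}$, there is a smooth function $\rho>0$ on this set with $\rho(Cw)=\rho(w)/\mu$.

Let $\Omega$ be the connected double cover of $\RR^2\setminus\{0\}$. A longitude of the component determines a lift $\widetilde A$ of $A$ to $\Omega\times\RR$. Consider the affine manifold
\[
Z\,:=\,(\Omega\times\RR)/\langle\widetilde A\rangle\, .
\]
The invariant function $f:=h\rho(w)$ identifies $Z$ with $T^2\times\RR$. Using the fundamental domain $1\leq h\leq\mu$, we see that the sets $\{0<f<\delta\}$, for small $\delta$, form a basis of deleted neighborhoods of the component in $Y$. The reflection $h\mapsto-h$ is an affine automorphism of $Z$ which changes the sign of $f$. Hence $\{|f|<\delta\}$ joins the corresponding ends of two copies of $Y\setminus\LL$. Doing this for every component, we get an affine structure on the double of the exterior of $\LL$.
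\end{proof}

A \emph{slit} is either a planar polygon in $\RR^3$, or a planar strip of constant width modulo a translation along it. Suppose that a neighborhood of a slit $P$ is embedded affinely in $Y\setminus\LL$ twice, with disjoint images. We call the two copies of $P$ its \emph{realizations}. To \emph{cross--glue} $P$, cut along both realizations and glue each side of the first to the opposite side of the second. The result is a branched affine manifold with link $\LL\cup\partial P$.

More generally, a realization of a slit $P'$ may be \emph{broken} along finitely many disjoint segments running across $P'$. At each break, one piece must end transversally in the interior of a realization of another slit $P$. The next piece must leave from the corresponding segment of the other realization of $P$, so that the two pieces, with their charts, continue each other once $P$ is cross--glued. We then say that $P'$ \emph{passes through} $P$.

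A \emph{system of slits} is a finite family of slits, each with two possibly broken realizations, whose pieces meet only at passages. The segments where a slit is passed through must be disjoint from its own breaks. They must also be disjoint from one another, except that one segment may be used in both of the two possible ways.

\begin{lemma}\label{system}
Cross--gluing all the slits of a system simultaneously produces a branched affine manifold. Its link consists of $\LL$ and the boundaries of the slits.
\end{lemma}

\begin{proof}
The assertion is local, and clear away from the passages. Near a passage, and the segments identified with it, first cross--glue the slits that are passed through. They are not broken there. The realizations of the remaining slits then become unbroken and disjoint, and can be cross--glued in the ordinary way.
\end{proof}

The relation of passing through is allowed to have cycles, and this will be essential. Since Lemma \ref{system} is local, it also applies when a part of $Y$ is already described by cross--gluing two sheets along a planar region, and we treat that region as part of a slit.

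\begin{definition}\label{block}
A \emph{block} is a branched affine manifold $Y$ with the following properties.
\begin{enumerate}
\item[(i)] Outside a compact set, $Y$ consists of finitely many \emph{ends}. Each has a chart onto the complement of a ball in $\RR^3$.
\item[(ii)] These charts belong to an atlas whose coordinate changes have linear parts in $\mathrm{GL}(3,\QQ)$, and the sides of $\LL$ have rational directions.
\item[(iii)] Each component of $\LL$ is a polygon with at least four sides, alternately called \emph{rails} and \emph{rungs}. The two rails adjacent to a rung lie in a common half--plane bounded by the line of the rung. Thus, near a rung, $Y$ consists of two sheets cross--glued along the planar region between the rails.
\item[(iv)] In each of these two sheets the rung extends to a straight line, called an \emph{axis}, which meets $\LL$ nowhere else. Outside a compact set the axis lies in one end, whose chart continues along the whole axis and maps it onto a line of $\RR^3$.
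\item[(v)] Distinct axes meet at most in their common rung, and axes belonging to the same end develop onto disjoint lines.
\end{enumerate}
\end{definition}

Theorem \ref{thm0} follows at once from the next two theorems.

\begin{theorem}\label{completion}
Let $Y$ be a block. Every compact subset of $Y$ disjoint from the link and the axes has a neighborhood which embeds affinely in a closed orientable affine manifold.
\end{theorem}

\begin{theorem}\label{existence}
Let $N$ be a closed connected orientable three--manifold. The complement of an open ball in $N$ embeds in some block, disjointly from the link and the axes.
\end{theorem}

\section{Completion of blocks}

In this section we prove Theorem \ref{completion}.

Assign a lattice $\Lambda\subset\QQ^3$ to each end of a block, and let $R$ be a large number. Replace the end by the complement of the same ball in the torus $\RR^3/R\Lambda$. The block becomes a closed manifold. Each axis closes up with period $Ra$, where $a\in\Lambda$ is primitive. Two disjoint lines with rational directions lie in distinct parallel planes of rational direction. Hence, for large $R$, no new intersections of axes appear.

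Suppose that an affine map with rational linear part identifies a rung $r$ with another rung $r'$, so that the rails at $r'$ prolong those at $r$. Match the two sheets at $r$ with those at $r'$, and assume that the periods of matching axes correspond. We call each of the two pairs of matching closed axes a \emph{window}.

For each window choose a thin strip which contains the axis in its interior and is transversal to the plane of the rails. This is a slit with one realization along each of the two axes. When the two strips are cross--glued, the planar regions ending at $r$ and $r'$ combine into one region passing through them. Both rungs disappear, and the rails continue straight. We say that $r$ and $r'$ have been \emph{joined}.

\subsection{Turning the rails into saddles}\label{prisms}

Let $r=[x,x']$ be a rung of a block $Y$. In a chart, prolong its rails beyond $r$ by segments $[x,y]$ and $[x',y']$, short enough that $xyy'x'$ is a convex quadrilateral. Choose a rational vector $v=v_r$ transversal to its plane. The \emph{prism} of $r$ is the double cover of $\RR^3$ branched along the octagon with successive vertices
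\[
x,\ y,\ y+v,\ x+v,\ x'+v,\ y'+v,\ y',\ x'\, .
\]
Its rungs are $r$, $r+v$, $[y,y+v]$ and $[y',y'+v]$. They are edges of the convex hull of the octagon, so the prism is a block with two ends.

Take two copies of $Y$ and one prism for each rung. Join the rung $r$ of the first copy to the rung $r$ of its prism. Join the rung $r$ of the second copy to $r+v_r$, using the translation by $v_r$.

Now let $e$ be a rail of $Y$ with direction $d$, running from $r_1$ to $r_2$, and write $v_i=v_{r_i}$ in a chart along $e$. The two copies of $e$ have been prolonged into the prism of $r_i$, where they end on a rung $[y_i,y_i+v_i]$. Suppose that $L\in\mathrm{GL}(3,\QQ)$ has positive determinant and satisfies
\begin{equation}\label{L}
Ld=2d\, ,\qquad Lv_1=v_2\, ,\qquad L\ \text{ has spectral radius $<1$ on }\ \RR^3/\RR d\, .
\end{equation}
Join these two rungs by the affine map with linear part $L$ which sends $y_1$ to $y_2$. Both copies of $e$ close up, with linear holonomy $L$. They are therefore saddles.

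The required choices can always be made. For generic $v_r$, the vectors $d,v_1,v_2$ are independent for every rail, and we may put $Lv_2=-v_1/4$. Give the ends of $Y$ arbitrary lattices. Give each end of the prism of $r$ a lattice with a basis containing $v_r$ and the primitive vector of the matching axis of $Y$. Then all periods correspond.

We call this collection of blocks and joinings the \emph{closure} of $Y$. The only components of its link which are not saddles are the edges of the strips along the windows. Their holonomy is a translation.

\subsection{Opening a window}\label{opening}

Use coordinates in which the identification of the two axes of a window is the identity. The window determines two commensurable lattices $\Lambda,\Lambda'$ and a vector $a$ primitive in both. The triple $(\Lambda,\Lambda',a)$, up to linear isomorphism, is its \emph{type}.

A \emph{frame} for this type consists of bases $(a,u_1,u_2)$ of $\Lambda$ and $(a,u_1',u_2')$ of $\Lambda'$ with $u_1'$ parallel to $u_1$. We put
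\[
u_3\,:=\,2a-u_1-u_2\, ,\qquad u_3'\,:=\,2a-u_1'-u_2'\, .
\]
The \emph{planes of the frame} are those spanned by $a$ and one of the $u_i$ or $u_i'$.

\begin{lemma}\label{frames}
Given finitely many planes containing $a$, there is a frame none of whose planes is among them.
\end{lemma}

\begin{proof}
Let a bar denote reduction modulo $\RR a$. The lifts to $\Lambda$ and $\Lambda'$ of an element of $\overline\Lambda\cap\overline{\Lambda'}$ differ by a rational multiple of $a$. This defines a homomorphism $\overline\Lambda\cap\overline{\Lambda'}\to\QQ/\ZZ$. Its image is cyclic, so its kernel contains primitive vectors of $\overline\Lambda\cap\overline{\Lambda'}$ in infinitely many directions.

Lift such a vector, in a permitted direction, to $w\in\Lambda\cap\Lambda'$. Write $w=pu+qa=p'u'+q'a$, where $u\in\Lambda$ and $u'\in\Lambda'$ have primitive reductions. The integers $p,p'$ are coprime. After adding a multiple of $a$ to $w$, we may therefore assume that $p\mid q$ and $p'\mid q'$. Put $u_1=w/p$ and $u_1'=w/p'$, and complete the bases. Adding large multiples of $u_1,u_1'$ to $u_2,u_2'$ makes the other planes permitted as well.
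\end{proof}

Fix once and for all an irrational number $s$. Given a frame, consider the following closed geodesics of $T=\RR^3/\Lambda$:
\[
U_0=\RR a\, ,\quad U_1=\RR u_1\, ,\quad U_2=su_1+\RR u_2\, ,\quad U_3=(s+\tfrac12)u_1+\RR u_3\, .
\]
We call $U_1\cup U_2\cup U_3$ the \emph{net} in $T$. For $i=0,1,2,3$, put $i^+=1,2,3,1$ respectively. Then $U_i$ meets $U_{i^+}$ exactly once, at
\[
0\, ,\qquad su_1\, ,\qquad su_1+\tfrac12u_2\, ,\qquad (s+\tfrac12)u_1
\]
respectively. These four points are distinct, and there are no other intersections because $s$ is irrational. For small $\eps>0$, the strip
\[
\Sigma_i\,:=\,U_i+[-\eps,\eps]\,u_{i^+}
\]
crosses $\Sigma_{i^+}$ transversally along a segment of $U_{i^+}$. Cut $\Sigma_i$ open along this segment, and lengthen the resulting parallelogram by one period at each end. Call it $P_i$, and call the two added pieces its \emph{stubs}. Do the same in $T'=\RR^3/\Lambda'$, using the same strip $\Sigma_0$. This gives three further parallelograms $P_1',P_2',P_3'$.

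Take six copies of $\RR^3$, and place in each one of the $P_i,P_i'$, $1\leq i\leq3$, unbroken. The other realization of $P_i$ is $\Sigma_i$, together with its stubs. These pass through $P_{i^+}$, and so lie in the copy of $\RR^3$ containing $P_{i^+}$. The same applies to $P_i'$. The two realizations of $P_0$ lie in $T$ and $T'$, with stubs passing through $P_1$ and $P_1'$. This is a system of seven slits. Let $Q$ be the manifold given by Lemma \ref{system}.

Declare the short sides of the parallelograms to be rungs. In each copy of $\RR^3$, two axes run along the short sides of the unbroken parallelogram. The axes at the ends of the stubs are parallel to its long sides and lie off its plane. Stubs of different slits lie in different planes. Hence $Q$ is a block. It has trivial linear holonomy, and each end has at most six axes, in exactly two directions. In $Q$ the two copies of $\Sigma_0$ are still cross--glued away from one segment, but the edges of $\Sigma_0$ have become rails.

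We choose the closure of $Q$ in a particular way. Give all ends, including those of the prisms, the same lattice $\Lambda_0:=\Lambda$. For each parallelogram take a positive basis $(d,d^*,v_2)$ of $\Lambda_0$, where $d$ is the direction of the rails and $d^*$ lies in their plane. Assign the primitive vectors $v_1:=2v_2+d$ and $v_2$ to its two rungs, and put
\begin{equation}\label{standard}
Ld=2d\, ,\qquad Ld^*=\tfrac12d^*\, ,\qquad Lv_2=\tfrac12v_2-d\, .
\end{equation}
Then \eqref{L} holds. In each prism, prolong the two rails by $|d|$ and $2|d|$ respectively, so that its axes stay apart as $\eps\to0$.

There are $14$ rungs and $14$ rails in $Q$, hence $42$ joinings and $84$ windows in its closure. The matrix in \eqref{standard} does not depend on the frame. Therefore each of these windows has one of only two types,
\[
(\ZZ^3,\ZZ^3,e_3)\qquad\text{and}\qquad(\ZZ^3,L\ZZ^3,e_3)\, ,
\]
which we call \emph{standard}.

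\subsection{Opening all the windows}

Let $Y$ be the block in Theorem \ref{completion}. We may assume that the given compact set is disjoint from the ends. We will use many copies of the blocks $Q$ to open all the windows, including their own. The choices are made in the following order.

\medskip\noindent\emph{Step 1: the frames.}
By Lemma \ref{frames}, we can fix for each standard type a list of $100$ frames, no two of which share a plane. We assign frames to windows one at a time. A window with vector $a$ involves two ends. We require that no plane of its frame contain any of the following vectors, in either end:
\begin{enumerate}
\item[(a)] the directions of the rails being joined;
\item[(b)] the direction of an axis not parallel to $a$;
\item[(c)] the displacement from its axis to another axis parallel to $a$;
\item[(d)] a direction of a net already assigned to another axis of that end.
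\end{enumerate}
First do this for the $m$ windows of the closure of $Y$, using Lemma \ref{frames}. Let $\mathcal F$ consist of these $m$ frames and the $200$ listed ones. Then, for each frame in $\mathcal F$, do it for the $84$ windows in the closure of the corresponding $Q$, evaluating (c) at $\eps=0$. Here at most $2(1+5+15)$ planes are excluded. So the frame can be taken from the lists, and $\mathcal F$ does not grow.

\medskip\noindent\emph{Step 2: sharing the windows.}
Let $n$ be a large prime. For each frame in $\mathcal F$, take $n^3$ copies of all the blocks in the closure of $Q$, indexed by $I:=\Lambda_0/n\Lambda_0$. Instead of closing their ends separately, we proceed as follows. Consider one end, with primitive axis directions $a$ and $b$, which we may assume independent modulo $n$. For each coset of $\langle a,b\rangle$ in $I$, take one torus $\RR^3/nR\Lambda_0$. For each $i$ in the coset, remove a ball around $Ri$ and attach the $i$--th copy there. A closed axis with direction $a$ now runs through the $n$ copies indexed by a coset of $\langle a\rangle$.

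A window thus serves $n$ rungs at once. The joinings between $Q$ and its prisms are translations, and we let them preserve the index. For a joining between two prisms, choose a bijection of $I$ which conjugates translation by $v_1$ to translation by $v_2$, and use it in both sheets. This is compatible with $Lv_1=v_2$. A rail now closes up after running through some number $k\geq1$ of copies. Its linear holonomy is $L^k$, so it is still a saddle.

The types of the windows are unchanged. Each of the $84$ windows has been replaced by $n^2$ windows, and we give these its frame. Choose $n$ so large that
\begin{equation}\label{count}
m+84\,|\mathcal F|\,n^2\,\leq\,2n^3\, .
\end{equation}
The left side is the total number of windows. The right side is the number of copies of $Q$ for each frame. Hence \emph{every window can be allotted a copy of the block $Q$ belonging to its frame, with distinct windows receiving distinct copies}.

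We impose one more condition on $n$. In an end as above, let $\xi$ be a primitive integral form on $\Lambda_0$ vanishing on $a$ and on the vector $u_1$ assigned to a given axis of direction $a$. By (b) we have $\xi(b)\neq0$. We require that $n$ divide none of these finitely many integers.

\medskip\noindent\emph{Step 3: placing the nets.}
Rescale all the tori by $1/R$. As $R\to\infty$, the removed balls shrink to points, and the closed axes converge to finitely many closed geodesics through these points. Call their union the \emph{skeleton}. For each window, choose a point $x$ on its limiting axis and the corresponding point in its other torus. Place the two nets of its frame with their origins at these points.

We claim that, for generic choices, the nets are disjoint and each meets the skeleton only at its origin. Moving $x$ slides the net along $a$. By (b) and (d), only finitely many positions make it meet a line of the skeleton not parallel to $a$, or a net assigned earlier in Step 1. Two nets arising from the same window of Step 1 are translates of each other. They too can be separated by sliding, since $a,u_i,u_j$ are independent for $i\neq j$.

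It remains to consider lines of the skeleton parallel to $a$. They miss $U_2$ and $U_3$ because $s$ is irrational. Apart from the line through $x$, they occur only in the tori of Step 2, where they are its translates by $kb$, $0<k<n$. These miss $U_1$ because $\xi(kb)\not\equiv0\pmod n$. This proves the claim.

Now fix $R$ large, and move each net slightly so that its origin lies on the actual axis. The nets remain disjoint and miss the removed balls. By (c), each misses all axes other than its own.

\medskip\noindent\emph{Step 4: the gluing.}
Finally choose $\eps$ small. For each window, discard the tori $T,T'$ of its allotted copy of $Q$, and draw the strips of that copy in the two tori of the window instead, along the axes and the nets. Copies of $Q$ which were not allotted keep their tori. By (a), the strip $\Sigma_0$ is transversal to the plane of the rails, and we use it as the strip of the window.

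For small $\eps$, these strips miss the given compact set and have only the intended intersections with each other, with the other slits and with the links. There is one exception. In a prism of $Q$, the two planes containing the rungs of direction $v$ are only $O(\eps)$ apart. There we translate $\Sigma_0$ along $u_1$, keeping the axis in its interior, until it protrudes from its own plane towards the other by less than the distance between them. We translate its second realization and both nets with it. The displacement is $O(\eps)$, so Step 3 is unaffected.

We now have a system of slits, including the planar regions between the rails which pass through the strips $\Sigma_0$. Those passages lie at the rungs, away from the break of $\Sigma_0$ at the origin of its net. Lemma \ref{system} gives a closed branched affine manifold. Every rung has been joined, and the edges of every window are parts of rails of a copy of $Q$. Hence every component of the link is one of the saddles found in Section \ref{prisms} or in Step 2. Lemma \ref{resolution} completes the proof of Theorem \ref{completion}. \qed

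\section{Existence of connected summands}

The main step towards Theorem \ref{existence} is the following proposition.

\begin{proposition}\label{sphere}
There is a block $G$ containing an embedded two--sphere $S$ and a straight line $z$, both disjoint from the link and the axes, such that $z$ runs from one end of $G$ to another and crosses $S$ exactly once.
\end{proposition}

\subsection{Slits in a Hopf manifold}

Let $H$ be the Hopf manifold defined by
\[
g(x,y,t)\,=\,(10^4x,\,10^4y,\,10^2t)\, .
\]
In the plane $y=0$ consider, for $j\in\ZZ$, the segments
\begin{align*}
b_j&:\quad x=10^j(t-10^j)\, , & \tfrac{11}{10}&\leq10^{-j}t\leq\tfrac{301}{11}\, ,\\
k_j&:\quad x=10^j(3\cdot10^j-t)\, , & 2&\leq10^{-j}t\leq33\, .
\end{align*}
In the direction of increasing $t$, the segment $b_j$ begins on $b_{j-1}$, the segment $k_j$ begins on $b_j$, and both end on $k_{j+1}$. There are no other intersections, and $g$ raises the indices by $2$.

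Thicken the segments to trapezoids $B_j,K_j$ given by $|y|\leq\omega(t)$, where
\[
\omega_{B_0}=t-\tfrac{11}{10}+\tfrac14 10^{-4}\, ,\qquad \omega_{K_0}=\omega_{B_1}=\tfrac12\, ,\qquad \omega_{K_1}=10(t-20)+\tfrac14\, ,
\]
and the others are determined by $g$--invariance. At both of its ends, each trapezoid is narrower than the one it meets. Indeed, at the beginnings of $B_0,K_0,B_1,K_1$ we have
\[
\tfrac14 10^{-4}<\tfrac12 10^{-4}\, ,\qquad \tfrac12<0.9\, ,\qquad \tfrac12<9.9\, ,\qquad \tfrac14<\tfrac12\, .
\]
Where $B_0$ and $K_0$ end, they have $\omega<27$, while $\omega_{K_1}>73$. Where $B_1$ and $K_1$ end, they have $\omega<3101$, while $\omega_{K_2}=5000$.

The boundary of the cube $[-7,7]^3$ embeds in $H$. It meets the trapezoids only in the face $t=7$, where it crosses $B_0$ and $K_0$.

\subsection{Construction of the sphere}

In coordinates $X_1,X_2,X_3$, consider the tetrahedron
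\[
\Delta\,:=\,\{2|X_2|-1\leq X_3\leq1-2|X_1|\}\, .
\]
We regard $X_3$ as the height. The two upper faces meet the two lower faces along a skew quadrilateral with vertices $(\pm1,0,-1)$ and $(0,\pm1,1)$. Let $V$ be the double cover of $\RR^3$ branched along this quadrilateral. It consists of two lifts $E_0,E_1$ of the closed exterior of $\Delta$ and two lifts $\Delta^\pm$ of $\Delta$. We label them so that $\Delta^+$ meets $E_1$ along the upper faces and $E_0$ along the lower faces. Thus $V$ is obtained by cross--gluing the two sheets
\[
V_0\,=\,E_0\cup\Delta^+\, ,\qquad V_1\,=\,E_1\cup\Delta^-
\]
along the upper faces. The rotations $(-X_1,-X_2,X_3)$ and $(X_2,X_1,-X_3)$ generate a group which permutes the vertices simply transitively. We lift it to $V$ so that it preserves $E_0$ and $E_1$. The second rotation then exchanges $\Delta^+$ and $\Delta^-$.

We attach a copy of $H$ at $c=(1,0,-1)$, and at the other vertices by symmetry. Put $\alpha=10^{-5}$, and let $\beta>0$ be a sufficiently small rational number. Let $\psi$ be the affine map which sends the intersection point of the lines of the two nonparallel sides of $B_0$ to $c$, and whose linear part is
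\[
(1,0,1)\mapsto\alpha(-1,0,2)\, ,\qquad(0,1,0)\mapsto\alpha(0,1,0)\, ,\qquad(10,0,1)\mapsto\beta(1,0,0)\, .
\]
Then $\psi(B_0)$ lies in the upper face at $c$, with its nonparallel sides on the quadrilateral. The rectangle $\psi(B_1)$ is horizontal and points away from $\Delta$. The rectangle $\psi(K_0)$ lies in $\Delta$, and its plane tends to that of the upper face as $\beta\to0$. We define a system of slits as follows.

\begin{enumerate}
\item[(1)] The second realization of $K_1$ is $\psi(K_1)\subset V_0$.

\item[(2)] Near $c$, regard the upper face as a slit. Its realization in $V_1$ stays in place. Its realization in $V_0$, on approaching $c$, is made to pass through $K_1$ and to continue as $B_0\subset H$.

\item[(3)] At its beginning, $B_1$ passes through $B_0$ into $V_1$. Continue it across $\Delta^-$, at height approximately $-1+19.8\,\alpha$. It unites with the copy of $B_1$ belonging to $(-1,0,-1)$ to form one rectangle.

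\item[(4)] Let $W$ be the square $\{|X_1|,|X_2|\leq\alpha,\ X_3=1-\alpha\}$, lifted so that it crosses $\Delta^+$ and protrudes into $E_1$. At its end, $K_0$ passes through $K_1$ into $V_0$. Continue it inside $\Delta^+$, just below the upper face, until it meets the interior of $W$. The square $W$ is shared with $(-1,0,-1)$.

\item[(5)] The second realizations of $W$, of $K_0$ and of the rectangle in (3) lie unbroken in new copies of $\RR^3$, one for each. Every end of a trapezoid which has not been continued above passes through the slit it meets and stops after a very short stub. The second realizations are given the corresponding lengths. In particular, the slit in (2) stops just before $c$.
\end{enumerate}

Let $G$ be the result of cross--gluing. For the slits just described, the rungs are the sides parallel to the $X_2$--axis. In each new copy of $\RR^3$, projection along this direction turns the slits into a segment with disjoint short segments attached, and the axes into the free endpoints.

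In $V$, the axes coming from $B_0$, $K_0$ and $W$ lie in $E_1$, at heights approximately $-1$, $-1+1.8\,\alpha$ and $1-\alpha$. The two axes of $K_1$ lie in $V_0$, at heights near $-1$. One passes above the upper face, and the other passes below both this face and $K_0$. The axes obtained by the second rotation are parallel to the $X_1$--axis and have the opposite heights. So all conditions of Definition \ref{block} hold.

\begin{proof}[Proof of Proposition \ref{sphere}]
We first find a sphere in the unmodified cover $V$. In $\Delta^+$, draw the two rectangles $\psi(K_0)$ belonging to $(\pm1,0,-1)$, prolonged up to $W$. Let $\Phi^+\subset\Delta^+$ consist of the points with $X_3\geq1-16\alpha$ and of two \emph{fins}, formed by the points on or vertically above these rectangles. Let $\Phi^-\subset\Delta^-$ be its image under the second rotation. Put
\[
U\,:=\,E_1\cup\Phi^+\cup\Phi^-\, .
\]
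The sets $\Phi^\pm$ collapse vertically onto $\partial E_1$. Hence the boundary $S_0$ of a thin regular neighborhood of $U$ is a two--sphere. We take this neighborhood with respect to a triangulation adapted to all the planes and lines under consideration.

The set $U$ contains the quadrilateral, the rectangles $K_0$, the squares $W$ and all the axes in $E_1$. For small $\beta$ it misses the rectangles in (3). It also misses the edges and axes of $\psi(K_1)$. So $S_0$ misses all of these.

Near $c$, the part of $U$ in $V_0$ is contained in the union of the upper face and the fin. Therefore $S_0$ meets the plane of $\psi(K_1)$ there only in the interior of $\psi(K_1)$. Move the part of $S_0\cap V_0$ between this plane and $c$ into $H$ by $\psi^{-1}$. By (1) and (2), it still fits together with the rest of $S_0$ in $G$.

For $t\leq9$, both sides of $B_0$ belong to $U$, one to $E_1$ and the other to $\Phi^-$. The section of $B_0$ and the fin at $t=7$ is contractible. Thus the transplanted surface meets $\{t=7\}$ in a single circle surrounding this section, and the circle cuts off the disk of $S_0$ lying in $t\leq7$. Replace this disk by the part of $\partial[-7,7]^3$ outside the circle. The new disk misses all the trapezoids. The rest of the transplanted surface lies in $7\leq t\leq34$, close to $B_0$ and the fin. It misses $B_1$ and the edges of all the trapezoids, and together with the new disk it embeds in $H$.

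Doing this at all four vertices gives an embedded sphere $S\subset G$ disjoint from the link and the axes. Let $z$ be the lift through $\Delta^+$ of the vertical line $X_1=X_2=\frac14$. It misses the link and the axes, runs from $E_0$ to $E_1$, and meets $U$ in a ray. So it crosses $S$ once.
\end{proof}

\subsection{A branched covering}

We use the following case of the wrinkling theorem of Eliashberg and Mishachev \cite[Theorem 1.5A]{EM}. If $N$ is a closed parallelizable three--manifold, there are a smooth map $f:N\to\RR^3$ and finitely many disjoint closed balls $D_i\subset N$ with these properties. The map $f$ is a local diffeomorphism outside the balls. Near $D_i$ it is equivalent, by diffeomorphisms of source and target, to the map
\[
(y,s)\,\longmapsto\,\big(y,\ s^3+3(|y|^2-1)s\big)\, ,\qquad (y,s)\in\RR^2\times\RR\, ,
\]
near the closed unit ball. Recall that every orientable three--manifold is parallelizable.

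\begin{lemma}\label{cover}
There is a branched covering $F:N\to S^3$ whose ramification link $\widetilde J$ lies in a ball, such that $F$ has local degree two along $\widetilde J$ and maps it homeomorphically onto a tame link $J$.
\end{lemma}

\begin{proof}
Let $\widetilde J$ be the union of the equators $\{|y|=1,\ s=0\}$ of the $D_i$. Adding small constant vectors to $f$ near the $D_i$, with cutoffs, makes their images disjoint. The map $f$ sends $D_i$ homeomorphically onto a tame lens--shaped ball. On $D_i$, replace $f$ by a homeomorphism onto the complementary ball in $S^3$ with the same boundary values.

Off the equator, the outer side of $\partial D_i$ is mapped into the lens. So the new map $F$ is a local homeomorphism there. Near the equator, the outside of $D_i$ covers the lens twice and its complement once, while $D_i$ now covers the complement once. Hence $F$ is a double branched covering near each equator. Finally, the disjoint balls $D_i$ lie in a common ball.
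\end{proof}

\subsection{Proof of Theorem \ref{existence}}

By a theorem of Negami \cite{Ne}, a given link type occurs in every rectilinear embedding of a sufficiently large complete graph. We may therefore assume that $J\subset\RR^3$ is polygonal, and that its vertices are rational points of the curve $(t,t^2,t^3)$. They are all vertices of the convex hull of $J$. The manifold $F^{-1}(\RR^3)$ is branched affine and satisfies (i) and (ii) of Definition \ref{block}.

For each vertex $c$ of $J$, choose a rational plane $\Pi$ which cuts off a small corner of the convex hull at $c$. Choose a small rectangle $P\subset\Pi$, with sides of rational directions, containing the section of the hull in its interior. Near $c$, two sheets of the covering are cross--glued along the planar sector between the two sides of $J$. Realize $P$ in each of these two sheets, obtaining two new slits.

Put the second realization of each in its own copy of $G$, as a small horizontal parallelogram around the point of $z$ at height $-10$. We use the same affine map for both, with rational linear part. We choose it so that the part of the sector beyond $\Pi$ becomes a very thin triangle along $z$, with apex at height $11$. Let the sector pass through $P$ in both sheets, and truncate it by a rung at height $10$. Declare two opposite sides of $P$ to be rungs.

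The result $Y$ is a block. Indeed, the new axes in $G$ are horizontal and far from the old ones. The axes in $F^{-1}(\RR^3)$ lie outside the convex hull, and they are disjoint for generic choices.

Let $\gamma\subset P$ be a circle surrounding the segment where the sector passes through $P$. It bounds a disk on the far side of $P$, in $G$. To obtain this disk, follow the boundary of a thin tube around the triangle up to $S$, and then take the part of $S$ outside the tube. These disks are pairwise disjoint and miss the link and the axes.

Let $C$ be a slightly enlarged convex hull of $J$, with its corners cut off by the planes $\Pi$. We may assume that each $C\cap\Pi$ lies in the interior of $P$ and contains $\gamma$, and that $C$ misses the axes. For each vertex $c$, attach to $C$ the cone from a point just beyond $c$ over the disk in $\Pi$ bounded by $\gamma$. This gives a ball $C'$ containing $J$, and $J$ meets each cone in an unknotted arc.

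The exterior of $J$ in $C'$ is therefore obtained from its exterior in $C$ by attaching a two--handle along each $\gamma$. Upstairs, the sheets which are not ramified at $c$ contribute balls attached along disks, and these do not change the topological type. Hence the exterior of $\widetilde J$ in $F^{-1}(C')$ is obtained from its exterior in $F^{-1}(C)$ by attaching two--handles along the two remaining lifts of each $\gamma$. The disks found above provide these handles inside $Y$.

Thus $Y$ contains, away from its link and axes, a copy of $N$ with a neighborhood of $\widetilde J$ and finitely many balls removed. By Lemma \ref{cover}, this contains a copy of the complement of one ball in $N$. \qed

\medskip
Theorem \ref{completion} embeds this punctured copy of $N$ in a closed orientable affine manifold. The component containing it has the form $N\#N'$. This proves Theorem \ref{thm0}.

\section{Some consequences}

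Applying Theorem \ref{thm0} to a connected sum answers Goldman's question:

\begin{corollary}
There are closed orientable affine three--manifolds which are not prime. Any finite list of orientable prime three--manifolds occurs among the summands of one of them.
\end{corollary}

The summand $N'$ in Theorem \ref{thm0} cannot be omitted, by \cite{Sm}. The affine structure cannot in general be special, by \cite{Ch00}. Our proof gives little information about $N'$.

By van Kampen's theorem we also have the following:

\begin{corollary}
The fundamental group of any closed orientable three--manifold is a free factor of the fundamental group of a closed affine three--manifold. In particular, the latter group can have infinitely many ends.
\end{corollary}

\subsection{$L^2$--Betti numbers}

Chern's conjecture predicts that closed affine manifolds have zero Euler characteristic. This would follow if their $L^2$--Betti numbers always vanished. That stronger statement is false.

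\begin{corollary}
For every $k\geq1$, there is a closed affine manifold of dimension $3k$ whose $L^2$--Betti numbers are positive in all degrees from $k$ to $2k$.
\end{corollary}

\begin{proof}
Let $M$ be given by Theorem \ref{thm0} for $N=(S^1\times S^2)\#(S^1\times S^2)$. The formula for connected sums and Poincar\'e duality give $b_1^{(2)}(\widetilde M)=b_2^{(2)}(\widetilde M)\geq1$. Now apply the K\"unneth formula to $M^k$. See \cite[Theorem 1.35]{Lu} for these three facts.
\end{proof}

These manifolds have zero Euler characteristic, so Chern's conjecture itself is not affected.

\end{document}
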